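\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Adv}{Adv}

\title{Low-degree statistics of random regular graphs\\ and their application to random lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
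\maketitle

\begin{abstract}
Let $G$ be a simple $d$-regular graph on $n$ vertices, with $d\ge3$ fixed. We consider testing whether $G$ is uniformly distributed or comes from a planted model, such as a regular block model or a noisy random lift. We prove that the Kesten--Stigum bound is the threshold for polynomial tests. Below it, the advantage of polynomials of degree up to $cn$ stays bounded, and we compute its limit. Above it, any diverging degree suffices. In particular, the hardness conjectures of Bandeira, Banks, Kunisky, Moore and Wein for the equitable block model, and of Kunisky and Yu for lifts of nonbipartite Ramanujan graphs, hold for polynomial tests of linear degree. The proof resembles in outline the evaluation scheme for permutation variables of Bao, Lin, Pan and Zhou [\emph{Ann. Statist.} \textbf{43} (2015) 2588--2623], and treats moments whose order is proportional to $n$.

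\medskip\noindent\emph{Keywords:} random regular graph, random lift, low-degree polynomial, Kesten--Stigum threshold, hypothesis test.
\end{abstract}

\section{Introduction}

\subsection{Graph model}
Fix $d\ge3$, let $N=dn$ be even and write $[N]=\{1,\dots,N\}$. We call the elements of $[N]$ \emph{half-edges}. Each of $n$ vertices owns $d$ of them, and $v(i)$ is the owner of $i$. A set $S$ of pairs of half-edges defines a multigraph $G(S)$, with an edge $v(i)v(i')$ for each $ii'\in S$. Let $\QQ$ be the uniform law on perfect matchings $M$ of $[N]$, and let $\cS$ be the event that $G(M)$ is simple. The law $\QQ_*$ of $G(M)$ given $\cS$ is uniform on simple $d$-regular graphs.

For the planted model, fix a finite set $\cA$ of \emph{colors} and $k$ \emph{classes}. Class $a$ comes with a multiset of $d$ colors, and $\psi_a$ is the uniform law on its orderings $(y_1,\dots,y_d)$. Every color occurs in some class. Split the vertices uniformly at random into classes of given sizes $n_a$, where $n_a/n\to\pi_a>0$. Then, independently, color the half-edges of each vertex of class $a$ according to $\psi_a$. This gives $x\in\cA^N$. The number $N_\alpha$ of half-edges of color $\alpha$ is deterministic. For a perfect matching $M$, let $m(\alpha,\beta)$ count the half-edges of color $\alpha$ whose partner has color $\beta$.

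\begin{defi}\label{def:model}
A law $\PP$ of $(x,M)$, with $x$ as above, is a \emph{planted model} if:
\begin{enumerate}
\item[(i)] the matrix $m$ is independent of $x$;
\item[(ii)] given $(x,m)$, the matching $M$ is uniform among those with counts $m$;
\item[(iii)] there is a fixed matrix $\kappa$ such that, for every $\eta>0$, the probability that $\max|m/N-\kappa|>\eta$ is exponentially small in $n$.
\end{enumerate}
We write $\PP_*$ for the law of $G(M)$ under $\PP$ given $\cS$.
\end{defi}

The limiting laws of one color and of two colors at a vertex are
\[
\nu(\alpha)=\sum_a\pi_a\psi_a(y_1=\alpha),\qquad
\Psi(\alpha,\beta)=\sum_a\pi_a\psi_a(y_1=\alpha,\,y_2=\beta).
\]
The matrix $\kappa$ is symmetric with row sums $\nu$. Set
\begin{equation}\label{eq:B}
K_0(\alpha,\beta)=\frac{\kappa(\alpha,\beta)}{\nu(\alpha)\nu(\beta)},\qquad
B=(d-1)(K_0-\one\one^{T})\Psi,
\end{equation}
and let $\rho$ be the spectral radius of $B$. The matrix $K_0\Psi$ is stochastic with invariant law $\nu$. It describes the colors met along a nonbacktracking walk. The \emph{Kesten--Stigum threshold} is $\rho^2=d-1$.

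If every half-edge is colored by the class of its owner, we get the degree-regular block model of \cite{BMR}. Random lifts are described in Section~\ref{sec:app}.

\subsection{Motivation from average-case complexity}
We observe only the graph, and wish to test
\[
\mathbf H_0:\ G\sim\QQ_*\qquad\text{against}\qquad \mathbf H_1:\ G\sim\PP_*.
\]
A standard way to assess the computational difficulty of such a problem is to restrict the test statistic to be a polynomial; see the survey \cite{Wein}. The \emph{advantage} at degree $D$ is
\[
\Adv_D=\sup_{\deg f\le D}\frac{\EE_{\PP_*}f}{(\EE_{\QQ_*}f^2)^{1/2}},
\]
where $f$ ranges over real polynomials in the entries of the adjacency matrix. We say that $f=f_n$ \emph{strongly separates} two sequences of laws if its standard deviation under each of them is of smaller order than the difference of its two means. If $\Adv_D=O(1)$, no polynomial of degree $D$ strongly separates $\PP_*$ from $\QQ_*$.

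For an Erd\H os--R\'enyi null, Hopkins and Steurer \cite{HS} found the Kesten--Stigum threshold of the block model by this method. Bandeira, Banks, Kunisky, Moore and Wein \cite{BBKMW} gave a bound for that model up to degree $o(n/\log n)$. They also conjectured that the noisy \emph{equitable} block model cannot be efficiently distinguished from $\QQ_*$ when its planted eigenvalue lies in $(-2\sqrt{d-1},2\sqrt{d-1})$. Kunisky and Yu \cite{KY} extended the conjecture to noisy random lifts of any Ramanujan multigraph. These conjectures imply that it is hard to certify good bounds on cuts, colorings and independent sets in random regular graphs.

For the regular models, the evidence in \cite{BBKMW,KY} consists of lower bounds against the local statistics hierarchy of Banks, Mohanty and Raghavendra \cite{BMR}. To our knowledge, the corresponding bound for polynomial tests has remained open, even at degree $\log n$. The usual calculation expands the likelihood ratio in a product basis, and $\QQ_*$ is not a product measure. The most closely related techniques that we know are those of Even, Giraud and Verzelen \cite{EGV}, who use the cumulant bounds of F\'eray \cite{Feray} for hidden permutations, and the almost orthonormal bases of \cite{CGGV}. In those works the observations are independent given the hidden variables. Here the observation is itself a random matching.

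\subsection{Main result}

\begin{thm}\label{thm:main}
Let $\PP$ be a planted model and let $D=D(n)\to\infty$.
\begin{enumerate}
\item[(i)] If $\rho^2<d-1$, there is $c>0$, depending only on the model, such that for $D\le cn$,
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\Adv_D^2=\exp\bigg(\sum_{\ell\ge3}\frac{(\tr B^\ell)^2}{2\ell(d-1)^\ell}\bigg)<\infty.
\end{equation}
In particular, no polynomial of degree at most $cn$ strongly separates $\PP_*$ from $\QQ_*$.
\item[(ii)] If $\rho^2>d-1$, some polynomial of degree at most $D$ strongly separates $\PP_*$ from $\QQ_*$.
\end{enumerate}
\end{thm}

\begin{rem}
Every function of a $d$-regular graph is a polynomial of degree at most $dn/2$, so (i) reaches a constant fraction of the largest possible degree. The limit \eqref{eq:limit} is approached by polynomials in the numbers of short cycles. The theorem concerns polynomial tests, and does not prove hardness for all efficient algorithms. We do not treat the case $\rho^2=d-1$ or a bipartite null. Part (ii) is the cycle counting argument of Mossel, Neeman and Sly \cite{MNS}, included to show that (i) is sharp.
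\end{rem}

\subsection{Methodologies of the proof}
Bao, Lin, Pan and Zhou \cite{BLPZ} faced a similar lack of independence for Spearman's rank correlation matrix, which is built from random permutations. They avoided verifying summability of the joint cumulants. In their scheme, cyclic products of second order terms are evaluated accurately, blocks of higher order receive only a rough bound, and the main terms are identified by comparison with reference models built from independent variables.

Our proof has a similar outline. Their estimates are for a fixed order, while ours must hold up to order $cn$. Our comparison has two steps. First, Lemma~\ref{lem:harm} bounds each orthogonal component of the likelihood ratio by a sum of squares of the kind that independent edges would give. It uses harmonic polynomials on matchings, which were studied by Filmus and Lindzey \cite{FL}. Second, Lemma~\ref{lem:mix} writes the mixed moments of the permuted classes and edges as a concentrated complex mixture of moments of independent variables. This is a quantitative form of the signed de Finetti representation; see \cite{KS}.

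After these two steps, only subgraphs without leaves contribute, as in the loop series of \cite{CC}. Cycles produce the threshold and the limit. For a vertex of higher degree, a bound by an arbitrary constant is enough. A separate argument passes from matchings to simple graphs. The limiting likelihood ratio is the one known from small subgraph conditioning \cite{Janson}. An exact limit of the advantage was used for the spiked Wigner model by Moitra and Wein \cite{MW}.

\subsection{Organization and notation}
Section~\ref{sec:app} applies Theorem~\ref{thm:main} to random lifts. Section~\ref{sec:pre} reduces the problem to a summation over partial matchings, and Section~\ref{sec:rough} bounds this summation. Section~\ref{sec:high} controls the high order components created by conditioning on $\cS$. Section~\ref{sec:limit} completes the proof.

The positive constants $c,C$ may depend on the model and may change between occurrences. We always take $n$ large. We write $(a)_r=a(a-1)\cdots(a-r+1)$. The set of matchings with $j$ pairs inside $A\subset[N]$ is $\cM_j(A)$, and $\cM_j=\cM_j([N])$. The set of half-edges covered by $S$ is $V(S)$. Norms and inner products of functions of $M$ are those of $L^2(\QQ)$.

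\section{Application on random lifts}\label{sec:app}

Let $k\ge2$, and let $H$ be a symmetric $k\times k$ matrix of nonnegative integers with row sums $d$. A \emph{lift} of $H$ is a graph with a partition into $k$ equal classes such that each vertex of class $a$ has $H_{ab}$ neighbors in class $b$. We take $n$ divisible by $2k$. Let $\lambda_H$ be the norm of $H$ on $\one^\perp$, and call $H$ \emph{Ramanujan} if $\lambda_H\le2\sqrt{d-1}$. The equitable block model is the case where $H$ is constant on the diagonal and constant off it.

Take as colors the pairs $(a,b)$ with $H_{ab}>0$, and give class $a$ the color $(a,b)$ with multiplicity $H_{ab}$. Let $M_0$ be uniform among the matchings that pair each color $(a,b)$ with $(b,a)$. Conditioned on being simple, $G(M_0)$ is a uniform random lift. We obtain $M=M_s$ from $M_0$ by one of two kinds of noise.
\begin{itemize}
\item \emph{Rewiring.} Here $s=1$. Delete $\lfloor\varepsilon N/2\rfloor$ uniformly chosen edges, where $0<\varepsilon<1$, and match the freed half-edges uniformly. Put $\theta=1-\varepsilon$.
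\item \emph{Swapping.} Here $s=\lfloor\delta n\rfloor$ with $\delta>0$. Obtain $M_r$ from $M_{r-1}$ by applying a uniform transposition of $[N]$. Put $\theta=e^{-4\delta/d}$.
\end{itemize}
Let $\PP$ be the resulting law. In $\PP_*$, only the final graph is conditioned to be simple. We also consider the \emph{stepwise} law $\PP'$ of the final graph, in which the whole process runs on simple graphs. It starts from a uniform random lift. For rewiring, the completion is uniform among the simple ones. For swapping, each step is conditioned to produce a simple graph different from the current one. Define
\[
\rho_H=\begin{cases}\sqrt{d-1},&\lambda_H\le2\sqrt{d-1},\\[2pt]
\frac12\big(\lambda_H+\sqrt{\lambda_H^2-4(d-1)}\big),&\lambda_H>2\sqrt{d-1}.\end{cases}
\]

\begin{cor}\label{cor:lift}
For either kind of noise, $\PP$ is a planted model with $\rho=\theta\rho_H$. If $\theta\rho_H<\sqrt{d-1}$, then for some $c>0$ we have $\Adv_{cn}=O(1)$, and no polynomial of degree at most $cn$ strongly separates $\PP_*$ or $\PP'$ from $\QQ_*$. This applies to every Ramanujan $H$ at every positive noise level.
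\end{cor}

\begin{proof}
\emph{The model.} The construction of $M$ from $x$ commutes with permutations of $[N]$. Moreover, the permutations that fix $x$ act transitively on the matchings with given counts. This proves (i) and (ii) of Definition~\ref{def:model}.

A uniformly chosen edge of $M_0$ is untouched with probability $\theta+o(1)$, and the other edges of $M$ have asymptotic color law $\nu\otimes\nu$. Thus $\EE m/N\to\kappa=\theta\kappa_0+(1-\theta)\nu\nu^T$, where $\kappa_0$ belongs to $M_0$. Changing one transposition, or switching two pairs in a matching, changes $m$ by $O(1)$. Azuma's inequality and the hypergeometric tail bound therefore give (iii); see \cite{Wormald} for the version for matchings.

\emph{The spectral radius.} The matrix $B$ kills constants. On functions of $\nu$-mean zero it equals $\theta B_H$, where
\[
(B_Hg)(a,b)=\bar g(b)-g(b,a),\qquad \bar g(b)=\sum_{b'}H_{bb'}g(b,b').
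\]
Suppose $B_Hg=zg$ with $g\ne0$ of mean zero and $z^2\ne1$. Then $(z^2-1)g(a,b)=z\bar g(b)-\bar g(a)$. Hence $\bar g$ is a nonzero vector in $\one^\perp$, and $zH\bar g=(z^2+d-1)\bar g$. So $z^2-\lambda z+d-1=0$ for an eigenvalue $\lambda$ of $H$ on $\one^\perp$. Conversely, an eigenvector $\phi$ for $\lambda$ and a root with $z^2\ne1$ give the eigenvector $z\phi(b)-\phi(a)$ of $B_H$. Hence $\rho=\theta\rho_H$, and Theorem~\ref{thm:main} gives the assertions about $\PP_*$.

\emph{The stepwise law.} Suppose that $f$ strongly separates $\PP'$ from $\QQ_*$. Normalize it so that $\EE_{\QQ_*}f=0$ and $\EE_{\PP'}f=1$. With $\widetilde\PP$ as in Lemma~\ref{lem:step} below,
\[
\EE_{\widetilde\PP_*}(f-1)^2\le C\operatorname{Var}_{\PP'}f\to0,\qquad \EE_{\QQ_*}f^2\to0.
\]
If $\deg f\le cn$, this contradicts Theorem~\ref{thm:main}(i) for $\widetilde\PP$.
\end{proof}

\begin{lem}\label{lem:step}
There is a planted model $\widetilde\PP$ with the same classes, colors and matrix $\kappa$ such that $\PP'\ge c\,\widetilde\PP_*$.
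\end{lem}

\begin{proof}
We use the local lemma for permutations \cite{ES,HSr} in the following form. Consider independent uniform permutations and a family of events $E$, each of which prescribes the images of some points. Call two events neighbors if they share a point or an image. If the probabilities of the neighbors of each event, itself included, sum to at most $1/4$, then none of the events occurs with probability at least $\prod_E(1-2\Pr(E))$.

Let $\cU=M_0\cup\dots\cup M_s$, and let $u(i)$ count the pairs of $\cU$ that contain $i$. Let $\cG$ be the event that
\[
M_r\ne M_{r-1}\ \text{for all }r,\qquad m\ge N\kappa/2\ \text{entrywise},\qquad \sum_iu(i)^2\le C_0n.
\]
For large $C_0$ we have $\PP(\cG)\ge c$. For rewiring, in fact, $\PP(\cG)\to1$. For swapping, the first condition has probability $(1-1/(N-1))^s$, and the third follows from Markov's inequality because $u(i)-1$ is dominated by a binomial variable with parameters $s$ and $4/N$. The event $\cG$ is invariant under simultaneous relabeling of $x$ and the history. Hence $\widetilde\PP=\PP(\,\cdot\mid\cG)$ is a planted model with matrix $\kappa$.

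We claim that for $M\in\cS$,
\begin{equation}\label{eq:history}
\PP\big(G(\cU)\text{ is simple}\mid x,M,\cG\big)\ge c.
\end{equation}
Group the edges of $M$ by their two colors, and orient the edges of each group consistently with the colors. Each group has at least $cn$ edges, since $\kappa>0$. Let $\sigma$ permute the oriented edges of each group uniformly and independently. It fixes $x$ and $M$, so it preserves the conditional law of the history. It therefore suffices to fix a history in $\cG$ and to bound from below the probability that $G(\sigma\cU)$ is simple.

Say that distinct half-edges $i,i'$ \emph{collide} if $v(\sigma i)=v(\sigma i')$. The two ends of an edge of $M$ never collide. Simplicity can fail in two ways.
\begin{enumerate}
\item[(a)] Two half-edges collide which form a pair of $\cU$ or have a common partner in $\cU$. There are $O(n)$ choices. By the Cauchy--Schwarz inequality, $O(n^{3/4})$ of them contain a given half-edge.
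\item[(b)] For disjoint pairs $ij,i'j'\in\cU$, both $i,i'$ and $j,j'$ collide. There are $O(n^2)$ choices, and $O(n^{3/2})$ of them contain a given half-edge. At least three edges of $M$ are involved, since $G(M)$ is simple.
\end{enumerate}
Split each failure according to the images of the $r$ edges of $M$ involved. Each resulting event has probability $O(n^{-r})$. For $r=2,3,4$, the numbers of possible images are $O(n),O(n),O(n^2)$, respectively. The numbers that use a given edge as an image are $O(1),O(1),O(n)$. So the probabilities of all events sum to $O(1)$, and those of the neighbors of any event sum to $O(n^{-1/4})$. The local lemma proves \eqref{eq:history}.

A history in $\cG$ with $G(\cU)$ simple is allowed in the stepwise process. Its probability there is at least its $\PP$-probability. Hence $\PP'(G)\ge c\,\PP(\cG,\,G(M)=G)$ for every simple $G$. Finally, $\widetilde\PP(\cS)\ge c$ by Lemma~\ref{lem:poisson} below.
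\end{proof}

We also obtain a lower bound for refutation by polynomials, in the sense of \cite{KVWX}. Let $\operatorname{mc}(G)$ be the largest fraction of the edges of $G$ that cross a cut.

\begin{cor}\label{cor:cut}
Let $\beta<\lfloor d/2+\sqrt{d-1}\rfloor/d$. There is $c>0$ with the following property for large $n$ divisible by $4$. If $\deg f\le cn$ and $f(G)\ge1$ for every simple $d$-regular $G$ with $\operatorname{mc}(G)\ge\beta$, then $\EE_{\QQ_*}f^2\ge c$.
\end{cor}

\begin{proof}
Take $k=2$ and $H_{12}=\lfloor d/2+\sqrt{d-1}\rfloor$, so that $H$ is Ramanujan. Use rewiring with $\varepsilon<H_{12}/d-\beta$. Then $f\ge1$ on the support of $\PP_*$, and Corollary~\ref{cor:lift} applies.
\end{proof}

By Friedman's theorem \cite{Friedman}, the least eigenvalue certifies $\operatorname{mc}(G)\le1/2+\sqrt{d-1}/d+o(1)$ with high probability under $\QQ_*$. When $d-1$ is an odd square, Corollary~\ref{cor:cut} shows that any fixed improvement on this bound requires linear degree.

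\section{Preliminaries and tools from harmonic analysis on matchings}\label{sec:pre}

Let $\cV_D$ be the real span of the functions $\one\{S\subset M\}$ with $|S|\le D$, and let $\Pi_D$ be the orthogonal projection onto it. Every polynomial of degree at most $D$ in the adjacency matrix of $G(M)$ belongs to $\cV_D$. For $S\in\cM_j$,
\[
p_j:=\QQ(S\subset M)=\frac1{(N-1)(N-3)\cdots(N-2j+1)}\ge N^{-j}.
\]

To $h:\cM_j\to\mathbb R$ associate the function on $[N]^{2j}$ which equals $h(\{i_1i_2,\dots,i_{2j-1}i_{2j}\})$ when the indices are distinct, and zero otherwise. We call $h$ \emph{harmonic} if this function sums to zero in each variable. Equivalently,
\begin{equation}\label{eq:harm}
\sum_{i'\notin V(T)\cup\{i\}}h(T\cup\{ii'\})=0\qquad\text{for all }T\in\cM_{j-1},\ i\notin V(T).
\end{equation}
Let $\cH_j$ be the space of these functions, with $\cH_0=\mathbb R$, and put
\[
Uh(M)=\sum_{S\in\cM_j}h(S)\one\{S\subset M\}.
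\]
The next lemma is the first step of the comparison.

\begin{lem}\label{lem:harm}
For $D\le N/4$, the space $\cV_D$ is the orthogonal sum of the spaces $U\cH_j$, $0\le j\le D$. Moreover, for $h\in\cH_j$ with $j\le N/4$,
\begin{equation}\label{eq:lower}
\|Uh\|^2\ge N^{-j}\sum_{S\in\cM_j}h(S)^2.
\end{equation}
\end{lem}

\begin{proof}
The orthogonal complement of $\cH_j$ in $\mathbb R^{\cM_j}$ is spanned by the indicators of the families summed over in \eqref{eq:harm}. Since $i$ has exactly one partner in $M$, the map $U$ sends such an indicator to $\one\{T\subset M\}\in\cV_{j-1}$. Thus $\cV_j=\cV_{j-1}+U\cH_j$.

Let $h\in\cH_j$ and $T\in\cM_{j-r}$, and split $[N]\setminus V(T)$ into two sets $A$ and $A'$. Then
\begin{equation}\label{eq:flip}
\sum_{R\in\cM_r(A)}h(T\cup R)=\sum_{R\in\cM_r(A')}h(T\cup R).
\end{equation}
Indeed, $2^rr!$ times the left side is a sum over $2r$ variables ranging over $A$. Moving the range of one variable from $A$ to $A'$ changes the sign, and we do this $2r$ times.

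Now let $S\in\cM_{j'}$ with $j'\le j$. Classify the matchings $S'\in\cM_j$ compatible with $S$ by $T=S\cap S'$. The remaining pairs of $S'$ lie outside $V(S)$, so \eqref{eq:flip} gives
\[
\big\langle\one\{S\subset M\},Uh\big\rangle
=\sum_{T\subset S}p_{j+j'-|T|}\sum_{R\in\cM_{j-|T|}(V(S\setminus T))}h(T\cup R).
\]
If $j'<j$, every inner sum is empty. This proves orthogonality. If $j'=j$, multiply by $h(S)$ and sum over $S$ to get
\[
\|Uh\|^2=\sum_{r=0}^jp_{j+r}\sum_{T\in\cM_{j-r}}\ \sum_{\substack{V\subset[N]\setminus V(T)\\|V|=2r}}\bigg(\sum_{R\in\cM_r(V)}h(T\cup R)\bigg)^2.
\]
All terms are nonnegative, and the term $r=0$ gives \eqref{eq:lower}.
\end{proof}

Harmonicity also allows us to center a kernel. For $h\in\cH_j$, a complex symmetric array $W$ and any $\phi:[N]\to\mathbb C$,
\begin{equation}\label{eq:center}
\sum_Sh(S)\prod_{ii'\in S}W(i,i')=\sum_Sh(S)\prod_{ii'\in S}\big(W(i,i')-\phi(i)-\phi(i')\big).
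\end{equation}
To see this, write the right side as a sum over $[N]^{2j}$ and expand the product. A term containing $\phi$ does not depend on the partner variable, so its sum against $h$ vanishes.

Let $L(M)=\PP(M)/\QQ(M)$, and let $L_j$ be the projection of $L$ onto $U\cH_j$. Suppose that $w:\cM_j\to\mathbb C$ satisfies
\begin{equation}\label{eq:rep}
\EE_{\PP}\,Uh=N^{-j}\sum_{S\in\cM_j}h(S)w(S)\qquad\text{for all }h\in\cH_j.
\end{equation}
Then \eqref{eq:lower} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:core}
\|L_j\|^2\le\|w\|_j^2:=N^{-j}\sum_{S\in\cM_j}|w(S)|^2.
\end{equation}
It remains to choose $w$ so that this summation is small.

\section{A rough bound on the summation (\ref{eq:core})}\label{sec:rough}

\subsection{Factorization of the summation}
This section proves the following estimate.

\begin{pro}\label{pro:level}
If $\rho^2<d-1$, there are $\gamma\in(0,1/4)$, $\zeta<1$ and $C$ such that $\|L_j\|\le C\zeta^j$ for all $j\le\gamma n$.
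\end{pro}

A \emph{parameter} is a pair $t=(q,K)$, where $q\in\mathbb C^k$ satisfies $\sum_aq_a=1$ and $K$ is a complex symmetric $\cA\times\cA$ matrix. Let $|t|$ be the largest modulus of a coordinate, and put $t_0=(\pi,K_0)$. Let $\EE_q$ denote summation over $x\in\cA^N$ against the product, over all vertices, of the complex weights $\sum_aq_a\psi_a$. Each factor has total mass one. The second step of the comparison is the following lemma.

\begin{lem}\label{lem:mix}
For every planted model there are $c_0>0$ and complex measures $\mu=\mu_n$ on parameters, of total mass one and total variation $O(1)$, such that
\begin{equation}\label{eq:mix}
\PP(S\subset M)=N^{-j}\int\EE_q\prod_{ii'\in S}K(x_i,x_{i'})\,d\mu(t),\qquad S\in\cM_j,\ j\le c_0n.
\end{equation}
Moreover, for each $\eta>0$ there is $c_\eta>0$ such that
\begin{equation}\label{eq:tail}
\int_{|t-t_0|>\eta}(2+|t|)^{c_\eta n}\,d|\mu|(t)\le e^{-c_\eta n}.
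\end{equation}
\end{lem}

We prove it in the next subsection. Define $\nu_q$ and $\Psi_q$ like $\nu$ and $\Psi$, with $q$ in place of $\pi$. Set
\[
K_t^\circ=(I-\one\nu_q^T)K(I-\nu_q\one^T),\qquad
w_t(S)=\EE_q\prod_{ii'\in S}K_t^\circ(x_i,x_{i'}).
\]
The entries of $K-K_t^\circ$ have the form $\phi(\alpha)+\phi(\beta)$. We insert \eqref{eq:mix} into $\EE_\PP Uh$ and apply \eqref{eq:center} separately for each $t$ and each $x$. This shows that \eqref{eq:rep} holds with
\begin{equation}\label{eq:w}
w=\int w_t\,d\mu(t).
\end{equation}

Call $S$ \emph{leafless} if no vertex owns exactly one half-edge of $V(S)$. Since $K_t^\circ\nu_q=0$, summing over the colors at such a vertex shows that
\begin{equation}\label{eq:leaf}
w_t(S)=0\qquad\text{unless $S$ is leafless.}
\end{equation}

\subsection{Bounds on mixed moments}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
We construct measures for $q$ and for $K$, and take their product.

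\emph{The classes.} Put $z_a=(n_a/n)e^{\mathrm i\varphi_a}$ and $z_+=\sum_az_a$. Push forward the measure
\[
\frac{\prod_an_a!}{n!}\;z_+^n\prod_az_a^{-n_a}\;\frac{d\varphi}{(2\pi)^k},\qquad\varphi\in[-\pi,\pi]^k,
\]
under the map $q=z/z_+$. For $(a_1,\dots,a_n)\in[k]^n$, the integral of $\prod_vq_{a_v}$ is $\prod_an_a!/n!$ if the class sizes are $(n_a)$, and zero otherwise. Thus the mixture of the $\EE_q$ is exactly the law of $x$.

By Stirling's formula, the modulus of the density is $O(n^{(k-1)/2})|z_+|^n$. Also,
\[
|z_+|^2=1-2\sum_{a<b}\frac{n_an_b}{n^2}\big(1-\cos(\varphi_a-\varphi_b)\big).
\]
Integration over the $k-1$ differences $\varphi_a-\varphi_1$ shows that the total variation is $O(1)$. When these differences are small modulo $2\pi$, the vector $q$ is close to $(\pi_a)$. Hence the variation outside any fixed neighborhood of $(\pi_a)$ is exponentially small. Finally $|q|\le1/|z_+|$, so the integral of $(2+|q|)^r$ against the variation is at most $n^C3^r$ for $r\le n$.

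\emph{The edges.} Order the colors. Suppose that $S$ has $j_{\alpha\beta}$ pairs with colors $\{\alpha,\beta\}$ and covers $r_\alpha$ half-edges of color $\alpha$. Conditioning on one pair at a time gives
\begin{equation}\label{eq:exact}
\PP(S\subset M\mid x,m)=
\frac{\prod_{\alpha<\beta}(m(\alpha,\beta))_{j_{\alpha\beta}}\ \prod_\alpha2^{j_{\alpha\alpha}}(m(\alpha,\alpha)/2)_{j_{\alpha\alpha}}}{\prod_\alpha(N_\alpha)_{r_\alpha}}.
\end{equation}
For an integer $1\le b\le N$, Cauchy's formula reads
\[
\frac{(b)_r}{N^r}=\frac{b!}{2\pi}\int_{-\pi}^{\pi}u^r\,(Nu)^{-b}e^{Nu}\,d\varphi,\qquad u=\frac bNe^{\mathrm i\varphi}.
\]
So the numbers $(b)_r/N^r$ are the moments of a complex measure on the circle $|u|=b/N$. Its density has modulus at most $C\sqrt b\,e^{-b(1-\cos\varphi)}$. Its total variation is therefore $O(1)$, and its variation on $\{|u-b/N|>\eta\}$ is at most $C\sqrt Ne^{-\eta^2N/2}$. For $b=0$ we use the point mass at zero.

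Let $u_{\alpha\beta}=u_{\beta\alpha}$ have this measure with $b=m(\alpha,\beta)$ for $\alpha<\beta$. Let $u_{\alpha\alpha}/2$ have it with $b=m(\alpha,\alpha)/2$. Let $g_\alpha=N/\Gamma_\alpha$, where $\Gamma_\alpha$ is a gamma variable of shape $N_\alpha+1$. Then $\EE g_\alpha^r=N^r/(N_\alpha)_r$ for $r\le N_\alpha$. This moment is at most $C^r$ for $r\le N_\alpha/2$, and $g_\alpha$ concentrates exponentially at $1/\nu(\alpha)$.

Take the product of these measures, set $K(\alpha,\beta)=u_{\alpha\beta}g_\alpha g_\beta$, and average over $m$. Since $m$ is independent of $x$, \eqref{eq:exact} gives \eqref{eq:mix}. The bounds above and Definition~\ref{def:model}(iii) show that $|\mu|(|t-t_0|>\eta)$ is exponentially small. They also give $\int(2+|t|)^r\,d|\mu|\le n^CC^r$ for $r\le cn$. The Cauchy--Schwarz inequality now yields \eqref{eq:tail} for small enough $c_\eta$.
\end{proof}

\subsection{Cyclic products and branch vertices}
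For a leafless $S$, let $\mathfrak b(S)$ be the number of vertices of degree at least three in $G(S)$. We call them \emph{branch vertices}. Let $\mathfrak c(S)$ be the number of components of $G(S)$ that are cycles, where loops and double edges are cycles of lengths one and two. Put $Z_t=K_t^\circ\Psi_q$. By \eqref{eq:B}, $Z_{t_0}=B/(d-1)$.

\begin{lem}\label{lem:weight}
The weight $w_t(S)$ is multiplicative over the components of $G(S)$, and a cycle of length $\ell$ contributes $\tr Z_t^\ell$. For each $\lambda>\rho/(d-1)$ there are $\eta>0$ and $C$ such that, for leafless $S\in\cM_j$,
\[
|w_t(S)|\le\lambda^jC^{\mathfrak b(S)+\mathfrak c(S)}\qquad\text{if }|t-t_0|\le\eta.
\]
For every $t$ we have $|w_t(S)|\le(2+|t|)^{Cj}$.
\end{lem}

\begin{proof}
The weight is a sum over the colors of the half-edges in $V(S)$. Each edge contributes an entry of $K_t^\circ$. Each vertex contributes a marginal of $\sum_aq_a\psi_a$, which is $\Psi_q$ for a vertex of degree two. This proves the first and last assertions.

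Choose an operator norm in which $Z_{t_0}$ has norm less than $\lambda$. The same holds for $Z_t$ when $|t-t_0|\le\eta$ with $\eta$ small. Then $\tr Z_t^\ell$ and the entries of $Z_t^{\ell-1}K_t^\circ$ are $O(\lambda^\ell)$, uniformly in $\ell$ and $t$.

The edges outside the cycle components form at most $d\,\mathfrak b(S)/2$ paths whose ends are branch vertices and whose interior vertices have degree two. After summing over its interior colors, a path of length $\ell$ contributes an entry of $Z_t^{\ell-1}K_t^\circ$. The sum over the colors at the branch vertices costs at most $C^{\mathfrak b(S)}$.
\end{proof}

The next lemma shows that the constant lost at each branch vertex does not move the threshold.

\begin{lem}\label{lem:count}
For each fixed integer $A\ge1$ there is $C$ such that, for $1\le j\le n$,
\[
N^{-j}\sum_{S\in\cM_j\ \mathrm{leafless}}A^{\mathfrak b(S)+\mathfrak c(S)}
\le C(j+1)^{A}(d-1)^j\exp\big(Cj\sqrt{j/n}\big).
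\]
\end{lem}

\begin{proof}
First fix $V=V(S)$, which determines $\mathfrak b(S)$. Choose a perfect matching $S_0$ of $V$ that pairs the two half-edges at each vertex of degree two. View $S$ and $S_0$ as partitions of $V$. Each cycle component of $G(S)$ is a block of their join $S\vee S_0$. Therefore
\[
\sum_{S\in\cM_j(V)}A^{\mathfrak c(S)}\le\sum_{S\in\cM_j(V)}A^{|S\vee S_0|}=A(A+2)\cdots(A+2j-2)\le2^jj!\,(j+1)^{A-1}.
\]
The equality follows by induction. A given half-edge is either matched to its $S_0$-partner, which closes a block, or to one of $2j-2$ others, which merges two pairs of $S_0$.

Next, the sum of $A^{\mathfrak b}$ over the admissible sets $V$ is the coefficient of $y^{2j}$ in
\[
\bigg(1+\binom d2y^2+A\sum_{r=3}^d\binom dry^r\bigg)^n.
\]
For $0<y\le1$ this coefficient is at most $y^{-2j}\exp\big(n\binom d2y^2(1+Cy)\big)$. With $y^2=2j/(N(d-1))$, the bound becomes
\[
\bigg(\frac{eN(d-1)}{2j}\bigg)^je^{Cjy}.
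\]
Multiply the two estimates and use $j!\le e\sqrt j\,(j/e)^j$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:level}}
We have $L_0=1$, so let $j\ge1$. Choose $\lambda$ with $\rho/(d-1)<\lambda<(d-1)^{-1/2}$, and take $\eta$ from Lemma~\ref{lem:weight}. For $|t-t_0|\le\eta$, \eqref{eq:leaf} and Lemmas~\ref{lem:weight} and~\ref{lem:count} give
\[
\|w_t\|_j^2\le C(j+1)^C\Big((d-1)\lambda^2e^{C\sqrt{j/n}}\Big)^j.
\]
If $\gamma$ is small, this is at most $C\zeta^{2j}$ for all $j\le\gamma n$, with some $\zeta\in(1/e,1)$. For arbitrary $t$, the same lemmas give $\|w_t\|_j\le(2+|t|)^{C_1j}$ with a constant $C_1\ge1$. Decrease $\gamma$ so that $\gamma\le c_0$ and $C_1\gamma\le c_\eta$. By \eqref{eq:core}, \eqref{eq:w} and \eqref{eq:tail},
\[
\|L_j\|\le\int\|w_t\|_j\,d|\mu|(t)\le C\zeta^j+e^{-c_\eta n}\le C\zeta^j+e^{-j}.
\]
This proves the proposition.\qed

\section{High order components}\label{sec:high}

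The advantage involves the norm of $f\one_\cS$, which can be much smaller than that of $f$. Also, $f\one_\cS$ need not have low degree. We show that its high order part is negligible relative to its own norm.

\begin{lem}\label{lem:simple}
Fix $\gamma\in(0,1/4)$ and put $J=\lfloor\gamma n\rfloor$. There is $c>0$ such that for every $f\in\cV_D$ with $D\le J/10$, the function $F=f\one_\cS$ satisfies
\[
\|F-\Pi_JF\|\le n^{-cn}\|F\|.
\]
\end{lem}

\begin{proof}
Permutations of $[N]$ act orthogonally on $L^2(\QQ)$ and preserve $\cV_J$. Let $r=\lfloor J/2\rfloor$. Choose transpositions $\tau_1,\dots,\tau_r$ successively, each uniform on the half-edges not yet used. Put $\tau_I=\prod_{i\in I}\tau_i$ and
\[
\Delta=\prod_{i=1}^r\frac{1-\tau_i}2=2^{-r}\sum_{I\subset[r]}(-1)^{|I|}\tau_I.
\]
We estimate $\EE_\tau\|\Delta F\|^2$ from both sides.

\emph{Lower bound.} We need two standard facts about the irreducible representation of $\operatorname{Sym}(A)$ indexed by a partition $\xi$ with first row $\xi_1$. By Young's rule, it contains a nonzero vector fixed by $\operatorname{Sym}(A')$ for a set $A'\subset A$ of size $\xi_1$. By Frobenius' formula (see \cite{DS}), the average of all transpositions acts on it as the scalar
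\[
\binom{|A|}2^{-1}\sum_i\bigg[\binom{\xi_i}2-\binom{\xi_i'}2\bigg]\le\frac{\xi_1-1}{|A|-1},
\]
where $\xi'$ is the conjugate partition.

Let $A\subset[N]$ have size at least $N-J$, and decompose $\cV_J^\perp$ under $\operatorname{Sym}(A)$. A function fixed by $\operatorname{Sym}(A')$ depends only on the pairs of $M$ with both ends outside $A'$. By inclusion--exclusion it lies in $\cV_{\lfloor(N-|A'|)/2\rfloor}$. Hence every constituent of $\cV_J^\perp$ has $\xi_1<N-2J$. For $\Phi\in\cV_J^\perp$ and a uniform transposition $\tau$ of $A$, it follows that
\[
\EE_\tau\Big\|\frac{1-\tau}2\Phi\Big\|^2=\frac12\,\EE_\tau\langle\Phi,(1-\tau)\Phi\rangle\ge\frac J{2N}\|\Phi\|^2.
\]
Apply this $r$ times. Since $\Delta$ commutes with $\Pi_J$,
\begin{equation}\label{eq:below}
\EE_\tau\|\Delta F\|^2\ge\Big(\frac J{2N}\Big)^r\|F-\Pi_JF\|^2\ge e^{-Cn}\|F-\Pi_JF\|^2.
\end{equation}

\emph{Upper bound.} Let $R(M,\tau)$ be the number of coordinates $i\in[r]$ on which the function $I\mapsto\one_\cS(\tau_IM)$ depends. It is unchanged when $M$ is replaced by $\tau_IM$. The function $I\mapsto\one\{S\subset\tau_IM\}$ depends on at most $2|S|$ coordinates. An alternating sum over $I$ kills every function that ignores a coordinate. Therefore $\Delta F(M)=0$ unless $R(M,\tau)\ge r-2D\ge r/2$. By Jensen's inequality and the invariance of $\QQ$,
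\begin{equation}\label{eq:above}
\EE_\tau\|\Delta F\|^2\le\|F\|^2\max_{M\in\cS}\Pr\nolimits_\tau\big(R(M,\tau)\ge r/2\big).
\end{equation}

Fix $M\in\cS$. For each $\tau_i=(a\ b)$, add to $G(M)$ a \emph{link} joining $v(a)$ and $v(b)$. All degrees stay at most $2d$. Call a link \emph{closing} if its ends are at distance at most five in the graph formed by $G(M)$ and the earlier links. Given the earlier links, this has probability at most $C/n$.

Call $e\in M$ \emph{unsafe} if, for some $I$, the pair $\tau_Ie$ gives a loop or is parallel to $\tau_Ie'$ for another $e'\in M$. For each half-edge $a$, the vertices $v(a)$ and $v(\tau_Ia)$ are equal or joined by a link. So an unsafe $e$ lies on a closed walk of length at most six which uses $e$ exactly once and uses at most one other edge of $G(M)$. This walk contains a cycle through $e$. The cycle contains a link because $G(M)$ is simple, and its latest link is closing.

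Thus the number of unsafe edges is at most $C$ times the number of closing links. The value $\one_\cS(\tau_IM)$ depends only on the images of the unsafe edges, so $R(M,\tau)$ is at most twice their number. Hence $R(M,\tau)\ge r/2$ forces at least $cr$ closing links. This has probability at most $2^r(C/n)^{cr}$. Combining this bound with \eqref{eq:below} and \eqref{eq:above} proves the lemma.
\end{proof}

\section{The limit of the advantage}\label{sec:limit}

\subsection{On the cycle counts}
Let $X_\ell$ be the number of cycles of length $\ell$ in $G(M)$, so that $\cS=\{X_1=X_2=0\}$. Put
\[
\omega_\ell=\frac{(d-1)^\ell}{2\ell},\qquad\delta_\ell=\frac{\tr B^\ell}{(d-1)^\ell}.
\]
Since $K_0\Psi$ is stochastic with invariant law $\nu$, we have $1+\delta_\ell=\tr(K_0\Psi)^\ell\in[0,|\cA|]$.

We use two elementary counts for fixed $j$. A leafless $S\in\cM_j$ with a branch vertex meets at most $j-1$ vertices, so there are $O(n^{j-1})$ of them. If $\sum_\ell\ell r_\ell=j$, the number of $S\in\cM_j$ made of vertex-disjoint cycles, $r_\ell$ of length $\ell$, is
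\begin{equation}\label{eq:cycles}
(1+o(1))\,N^j\prod_\ell\frac{\omega_\ell^{r_\ell}}{r_\ell!}.
\end{equation}

\begin{lem}\label{lem:poisson}
Under any planted model, the variables $X_\ell$ converge jointly, with all mixed moments, to independent Poisson variables with means $\omega_\ell(1+\delta_\ell)$. Under $\QQ$ the same holds with means $\omega_\ell$. In particular, $\PP(\cS)$ and $\QQ(\cS)$ have positive limits, and the statements for $\ell\ge3$ also hold under $\PP_*$ and $\QQ_*$.
\end{lem}

\begin{proof}
A mixed factorial moment is a sum of $\PP(S\subset M)$ over tuples of distinct cycles with union $S$. By Lemma~\ref{lem:mix}, $\PP(S\subset M)=O(N^{-|S|})$ for bounded $|S|$. If two of the cycles meet, their union has a branch vertex, so these tuples contribute $O(1/n)$. For vertex-disjoint cycles, Lemma~\ref{lem:mix} shows that $N^{|S|}\PP(S\subset M)$ tends to the product of the factors $\tr(K_0\Psi)^\ell$. Now apply \eqref{eq:cycles}. The law $\QQ$ is the case of a single color. The last assertion follows from independence in the limit and uniform integrability.
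\end{proof}

\subsection{Below the threshold}
Assume $\rho^2<d-1$, so that $\sum_\ell\omega_\ell\delta_\ell^2<\infty$. Take $\gamma$ from Proposition~\ref{pro:level}, put $J=\lfloor\gamma n\rfloor$, and let $D\le J/10$.

For fixed $j$, the function $w$ in \eqref{eq:w} is bounded and supported on leafless matchings. On a union of vertex-disjoint cycles it tends to the product of the corresponding $\delta_\ell$. By \eqref{eq:core} and the two counts above,
\[
\limsup_{n\to\infty}\|L_j\|^2\le\sum_{(r_\ell):\,\sum\ell r_\ell=j}\ \prod_\ell\frac{(\omega_\ell\delta_\ell^2)^{r_\ell}}{r_\ell!}.
\]
Proposition~\ref{pro:level} allows us to sum over $j$, which gives
\begin{equation}\label{eq:norm}
\limsup_{n\to\infty}\|\Pi_JL\|^2\le\exp\Big(\sum_{\ell\ge1}\omega_\ell\delta_\ell^2\Big).
\end{equation}

Let $Y_\ell$ be independent Poisson variables with means $\omega_\ell$, and set
\[
\Lambda_s=\prod_{\ell\ge s}(1+\delta_\ell)^{Y_\ell}e^{-\omega_\ell\delta_\ell}.
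\]
The partial products form an $L^2$-bounded martingale, and $\EE\Lambda_s^2=\exp(\sum_{\ell\ge s}\omega_\ell\delta_\ell^2)$. The right side of \eqref{eq:limit} is $\EE\Lambda_3^2$.

Let $p$ be a fixed polynomial in finitely many variables. Then $p(X)\in\cV_J$ for large $n$. By Lemma~\ref{lem:poisson},
\[
\langle p(X),\Pi_JL\rangle=\EE_\PP\,p(X)\to\EE\,p(Y)\Lambda_1.
\]
Together with \eqref{eq:norm}, this yields
\[
\limsup_{n\to\infty}\|\Pi_JL-p(X)\|^2\le\EE(\Lambda_1-p(Y))^2.
\]
Polynomials are dense in $L^2$ of the law of $Y$. Letting $p(Y)$ approach $\Lambda_1$ and using Lemma~\ref{lem:poisson} again, we obtain
\begin{equation}\label{eq:restricted}
\limsup_{n\to\infty}\|\one_\cS\Pi_JL\|^2\le\EE\big[\one\{Y_1=Y_2=0\}\Lambda_1^2\big]
=\EE\Lambda_3^2\,\lim_{n\to\infty}\frac{\PP(\cS)^2}{\QQ(\cS)}.
\end{equation}
Here the last limit equals $\exp(-\sum_{\ell\le2}\omega_\ell(1+2\delta_\ell))$.

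We also need a crude bound on $L$. When $S$ is a perfect matching with counts $m$, the numerator in \eqref{eq:exact} is at most $2^{N/2}(N/2)!$ and the denominator is at least $N!/|\cA|^N$. Hence $L\le|\cA|^N$.

Now let $\deg f\le D$ and $F=f\one_\cS$. By Lemma~\ref{lem:simple},
\[
\langle F,L\rangle=\langle F,\one_\cS\Pi_JL\rangle+\langle F-\Pi_JF,L\rangle
\le\|F\|\big(\|\one_\cS\Pi_JL\|+n^{-cn}|\cA|^N\big).
\]
We have $\EE_{\PP_*}f=\langle F,L\rangle/\PP(\cS)$ and $\EE_{\QQ_*}f^2=\|F\|^2/\QQ(\cS)$. Thus \eqref{eq:restricted} gives $\limsup\Adv_D^2\le\EE\Lambda_3^2$.

For the reverse inequality, take $f=p(X_3,X_4,\dots)$ with $p$ fixed. Its degree in the adjacency matrix is bounded, hence eventually at most $D$. Lemma~\ref{lem:poisson} gives
\[
\liminf_{n\to\infty}\Adv_D\ge\frac{\EE\,p(Y_3,Y_4,\dots)\Lambda_3}{(\EE\,p(Y_3,Y_4,\dots)^2)^{1/2}}.
\]
Letting $p$ approximate $\Lambda_3$ proves Theorem~\ref{thm:main}(i).

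\subsection{Above the threshold}
Assume $\rho^2>d-1$. The rational function $\sum_{\ell\ge1}z^\ell\tr B^\ell$ has a pole at the reciprocal of every nonzero eigenvalue of $B$. Hence $\limsup_\ell|\tr B^\ell|^{1/\ell}=\rho$, and $\omega_\ell\delta_\ell^2\to\infty$ along a sequence of lengths $\ell$.

For fixed $\ell\ge3$, the difference of the means of $X_\ell$ under $\PP_*$ and $\QQ_*$ tends to $\omega_\ell\delta_\ell$. Both limiting variances are at most $|\cA|\omega_\ell$. Let $\ell=\ell(n)\le D$ tend to infinity sufficiently slowly along the above sequence. Then $X_\ell$, which has degree $\ell$, strongly separates the two laws. This proves Theorem~\ref{thm:main}(ii).\qed

\begin{thebibliography}{99}
\small
\bibitem{BBKMW} A. S. Bandeira, J. Banks, D. Kunisky, C. Moore and A. S. Wein (2021). Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. \emph{Proc. COLT}.
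\bibitem{BMR} J. Banks, S. Mohanty and P. Raghavendra (2021). Local statistics, semidefinite programming, and community detection. \emph{Proc. SODA}.
\bibitem{BLPZ} Z. Bao, L.-C. Lin, G. Pan and W. Zhou (2015). Spectral statistics of large dimensional Spearman's rank correlation matrix and its application. \emph{Ann. Statist.} \textbf{43} 2588--2623.
\bibitem{CGGV} A. Carpentier, S. M. Giancola, C. Giraud and N. Verzelen (2025). Low-degree lower bounds via almost orthonormal bases. Preprint.
\bibitem{CC} M. Chertkov and V. Y. Chernyak (2006). Loop series for discrete statistical models on graphs. \emph{J. Stat. Mech.} P06009.
\bibitem{DS} P. Diaconis and M. Shahshahani (1981). Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{57} 159--179.
\bibitem{ES} P. Erd\H os and J. Spencer (1991). Lopsided Lov\'asz local lemma and Latin transversals. \emph{Discrete Appl. Math.} \textbf{30} 151--154.
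\bibitem{EGV} B. Even, C. Giraud and N. Verzelen (2025). Computational barriers for permutation-based problems, and cumulants of weakly dependent random variables. arXiv:2507.07946.
\bibitem{Feray} V. F\'eray (2018). Weighted dependency graphs. \emph{Electron. J. Probab.} \textbf{23}.
\bibitem{FL} Y. Filmus and N. Lindzey (2022). Harmonic polynomials on perfect matchings. \emph{S\'em. Lothar. Combin.} \textbf{86B}.
\bibitem{Friedman} J. Friedman (2008). A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} \textbf{195}.
\bibitem{HSr} D. G. Harris and A. Srinivasan (2017). A constructive Lov\'asz local lemma for permutations. \emph{Theory Comput.} \textbf{13}.
\bibitem{HS} S. B. Hopkins and D. Steurer (2017). Efficient Bayesian estimation from few samples: community detection and related problems. \emph{Proc. FOCS}.
\bibitem{Janson} S. Janson (1995). Random regular graphs: asymptotic distributions and contiguity. \emph{Combin. Probab. Comput.} \textbf{4} 369--405.
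\bibitem{KS} G. J. Kerns and G. J. Sz\'ekely (2006). De Finetti's theorem for abstract finite exchangeable sequences. \emph{J. Theoret. Probab.} \textbf{19} 589--608.
\bibitem{KVWX} P. K. Kothari, S. S. Vempala, A. S. Wein and J. Xu (2023). Is planted coloring easier than planted clique? \emph{Proc. COLT}.
\bibitem{KY} D. Kunisky and X. Yu (2024). Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. \emph{Proc. FOCS}.
\bibitem{MW} A. Moitra and A. S. Wein (2025). Precise error rates for computationally efficient testing. \emph{Ann. Statist.} \textbf{53}.
\bibitem{MNS} E. Mossel, J. Neeman and A. Sly (2015). Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields} \textbf{162} 431--461.
\bibitem{Wein} A. S. Wein (2025). Computational complexity of statistics: new insights from low-degree polynomials. arXiv:2506.10748.
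\bibitem{Wormald} N. C. Wormald (1999). Models of random regular graphs. In \emph{Surveys in Combinatorics} 239--298. Cambridge Univ. Press.
\end{thebibliography}

\end{document}
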